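\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\renewcommand{\thetheorem}{\Alph{theorem}}
\newtheorem{theo}{Theorem}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\cL}{\mathcal L}
\newcommand{\cA}{\mathcal A}
\newcommand{\cT}{\mathcal T}
\newcommand{\cF}{\mathcal F}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}

\title[Bubbles and Onofri inequalities of every order]{Classification of bubbles and sharp Onofri inequalities for Adams embeddings of every order and their applications}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify the finite mass solutions of the quasilinear Liouville equation associated with Adams' inequality in $W^{m,n/m}$, for all $2\le m<n$. Every solution with subquadratic growth is obtained from a single radial function by translation and dilation. We also prove the sharp Onofri inequality of order $m$ and find all its extremals, both in $\R^n$ and on weighted Sobolev spaces. As an application, we determine the mass and the profile of each blow-up point of the corresponding mean field equation.
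\end{abstract}

\maketitle

\section{Introduction}

At a critical Sobolev embedding, compactness is lost through concentration, and the concentrating profiles solve an equation in the whole space. Knowing these profiles, the bubbles, is the first step in the study of extremal functions and of blow-up. For embeddings of exponential type, see for instance \cite{BM,LS,LY,DM} and references therein.

Let $1\le m<n$ and $p=n/m$. Write $\nabla^mu=\Delta^{m/2}u$ for $m$ even and $\nabla^mu=\nabla\Delta^{(m-1)/2}u$ for $m$ odd. Extending Moser's theorem \cite{Moser}, Adams \cite{Adams} found the largest $\beta=\beta_{m,n}$ for which $\int_\Omega e^{\beta|u|^{p'}}\dd x$ is bounded on $\{u\in W^{m,p}_0(\Omega):\|\nabla^mu\|_{L^p}\le1\}$, where $\Omega\subset\R^n$ is bounded.

Do \'O, Lu and Ponciano \cite{DLP} obtained a counterpart on weighted Sobolev spaces, in which the dimension and the exponent are free parameters. Let $\Delta_\gamma u=u''+\gamma u'/r$. Define $\nabla^k_\gamma$ from $\Delta_\gamma$ and $\mathrm d/\mathrm dr$ as above, and put
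\[
c_{k,\gamma}=\prod_{i=1}^{\lfloor (k-1)/2\rfloor}2i\ \prod_{i=0}^{\lfloor k/2\rfloor-1}(\gamma-1-2i).
\]
Their result reads as follows.

\begin{theorem}\label{theoA}
Let $k\ge1$, $p>1$ and $\theta>-1$. Suppose $\gamma>k-1$ if $k$ is even and $\gamma>k-2$ if $k$ is odd. Consider the functions $u$ in the weighted Sobolev space $X^{k,p}_R$ with Navier conditions at $r=R$ and $\int_0^R|\nabla^k_\gamma u|^pr^{kp-1}\dd r=1$. Then $R^{-\theta-1}\int_0^Re^{\mu|u|^{p'}}r^\theta\dd r$ is bounded uniformly in $u$ and $R$ if and only if $\mu\le\mu_0:=(\theta+1)c_{k,\gamma}^{p'}$.
\end{theorem}

In this notation $\beta_{m,n}=n\sigma^{p'-1}c_{m,n-1}^{p'}$, where $\sigma=|\mathbb S^{n-1}|$. The bubbles of Adams' embedding are the solutions $u\in W^{m,p}_{\rm loc}(\R^n)$ of
\begin{equation}\label{liouville}
\cL u=e^u\ \text{ in }\R^n,\qquad\int_{\R^n}e^u\dd x<\infty,
\end{equation}
where
\[
\langle\cL u,\varphi\rangle=\int|\nabla^mu|^{p-2}\nabla^mu\cdot\nabla^m\varphi\dd x,\qquad\varphi\in C_c^\infty .
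\]
They have been classified in two cases. The first is due to Chen and Li \cite{CL} for $n=2$ and to Esposito \cite{Esp} in general. The second is due to Lin \cite{Lin}, Wei and Xu \cite{WX} and Martinazzi \cite{Mar}.

\begin{theorem}\label{theoB}
Let $u$ solve \eqref{liouville}. Up to a translation and a dilation, and with a dimensional constant $C_n$, the following holds.

If $m=1$, then $e^u=C_n(1+|x|^{n/(n-1)})^{-n}$.

If $n=2m$ and $u=o(|x|^2)$ at infinity, then $e^u=C_n(1+|x|^2)^{-n}$.
\end{theorem}

In the same two cases the bubbles are the extremals of a sharp inequality. It was proved by Onofri \cite{Onofri} for $n=2$, by Beckner \cite{Beckner} and Carlen and Loss \cite{CaLo} for $n=2m$, and by del Pino and Dolbeault \cite{dPD} for $m=1$; see also \cite{ABG,BCM}.

These are the two cases in which the energy $\int|\nabla^mu|^p\dd x$ is conformally invariant, and the blow-up analysis of Adams' inequality in \cite{LY,DM,CD} is restricted to $n=2m$. For the other pairs $(m,n)$ the operator $\cL$ is both quasilinear and of higher order, and no explicit solution of \eqref{liouville} is known. An upper bound for the concentration level was given in \cite{OM}. To our knowledge, neither the symmetry nor the uniqueness of the bubble was known, and no inequality of Onofri type with its extremals was available. Our objective is to settle these questions for all $m$ and $n$.

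\subsection{Description of the main results}
Set
\[
\Lambda=(p'\beta_{m,n})^{p-1}=\sigma c_{m,n-1}^p(np')^{p-1}.
\]

\begin{theo}\label{theo1}
Let $2\le m<n$ and $p=n/m$.

$\mathrm{(a)}$ Problem \eqref{liouville} has a radial, strictly decreasing solution $U\in C^m(\R^n)$ with $U(0)=0$ and $\int_{\R^n}e^U\dd x=\Lambda$. There are $U_\infty\in\R$ and $\delta>0$ such that, as $|x|\to\infty$,
\begin{equation}\label{asym}
\partial^i\big(U+np'\log|x|-U_\infty\big)=O(|x|^{-i-\delta}),\qquad0\le i\le m.
\end{equation}

$\mathrm{(b)}$ If $u$ solves \eqref{liouville} and
\begin{equation}\label{growth}
\fint_{B_R}|u|\dd x=o(R^2)\quad\text{as }R\to\infty,
\end{equation}
then $u(x)=U(\lambda(x-x_0))+n\log\lambda$ for some $\lambda>0$ and $x_0\in\R^n$.
\end{theo}

\begin{remark}
We assume no sign for the derivatives of $u$, no upper bound for $u$ and no integral representation. In general \eqref{growth} cannot be weakened to $O(R^2)$, because for $n=2m\ge4$ there are solutions with quadratic decay \cite{CC}.
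\end{remark}

\begin{remark}
For $m=2$, Theorem \ref{theo1} classifies the solutions of the Hamiltonian system $-\Delta u=|v|^{\frac2{n-2}-1}v$, $-\Delta v=e^u$. This system sits at the endpoint of the critical hyperbola.
\end{remark}

Let $\mathcal D$ be the space of all $\varphi\in W^{m,p}_{\rm loc}(\R^n)$ such that, for some $\delta>0$, one has $\partial^i\varphi=O(|x|^{-i-\delta})$ at infinity for $0\le i\le m$. Define the probability measure $\mathrm d\mu=\Lambda^{-1}e^U\dd x$ and
\[
\mathcal R(\xi,\zeta)=\tfrac1p|\xi+\zeta|^p-\tfrac1p|\xi|^p-|\xi|^{p-2}\xi\cdot\zeta .
\]

\begin{theo}\label{theo2}
Let $2\le m<n$ and $p=n/m$. For all $\varphi\in\mathcal D$,
\begin{equation}\label{onofri}
\log\int_{\R^n}e^\varphi\dd\mu-\int_{\R^n}\varphi\dd\mu\le\frac1\Lambda\int_{\R^n}\mathcal R(\nabla^mU,\nabla^m\varphi)\dd x.
\end{equation}
Equality holds if and only if $U(x)+\varphi(x)=U(\lambda(x-x_0))+np'\log\lambda$ for some $\lambda>0$ and $x_0\in\R^n$. In particular, the constant $1/\Lambda$ is sharp.
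\end{theo}

\begin{remark}
For $n=2m$ we have $\mathcal R=\frac12|\nabla^m\varphi|^2$, and \eqref{onofri} is Beckner's inequality. For $m=1$ the same formula is the inequality of \cite{dPD}.
\end{remark}

Both theorems rest on a one-dimensional result, which holds in the full range of Theorem \ref{theoA}. We call $u\in C^k(0,\infty)$ a \emph{regular solution} if the following conditions hold: $\int_0^\infty e^ur^\theta\dd r<\infty$; the functions $ru'$ and $r^k\nabla_\gamma^ku$ are bounded; $r^k\nabla^k_\gamma u\to0$ as $r\to0$; and
\[
\int_0^\infty|\nabla^k_\gamma u|^{p-2}\nabla^k_\gamma u\,\nabla^k_\gamma\varphi\,r^{kp-1}\dd r=\int_0^\infty e^u\varphi\,r^\theta\dd r,\qquad\varphi\in C_c^\infty(0,\infty).
\]

\begin{theo}\label{theo3}
Let $k,p,\theta,\gamma$ be as in Theorem \ref{theoA}, and let $\Lambda_0=(p'\mu_0)^{p-1}$.

$\mathrm{(a)}$ There is a regular solution $\cU$ with $\cU(0^+)=0$, and every regular solution is of the form $\cU(\lambda r)+(\theta+1)\log\lambda$. Moreover, $\cU$ is strictly decreasing and $\int_0^\infty e^{\cU}r^\theta\dd r=\Lambda_0$.

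$\mathrm{(b)}$ Let $\varphi\in W^{k,p}_{\rm loc}(0,\infty)$ be bounded, with $\varphi\to0$ as $r\to\infty$ and $r^k\nabla^k_\gamma\varphi\in(L^1\cap L^p)(\mathrm dr/r)$. Then
\[
\log\Big(\frac1{\Lambda_0}\int_0^\infty e^{\cU+\varphi}r^\theta\dd r\Big)\le\frac1{p\Lambda_0}\int_0^\infty\big(|\nabla^k_\gamma(\cU+\varphi)|^p-|\nabla^k_\gamma\cU|^p\big)r^{kp-1}\dd r.
\]
Equality holds if and only if $\cU+\varphi=\cU(\lambda r)+(\theta+1)p'\log\lambda$ for some $\lambda>0$.
\end{theo}

The main observation is that, in the variable $t=\log r$, the inverse of the nonlinear operator is built from two convolutions with a probability law. As a result, the dual energy is a supremum of linear functionals of the monotone transport map, and the free energy is displacement convex in the sense of McCann \cite{McCann}. This gives uniqueness and the sharp inequality without any formula for the bubble. One-dimensional transport has been used for the logarithmic Hardy--Littlewood--Sobolev inequality by Calvez and Carrillo \cite{CaCa}, and for Moser's first order inequality by Li and Sun \cite{LiSun}.

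To prove symmetry we compare a Pohozaev identity with the isoperimetric inequality. For second order equations this idea goes back to Lions \cite{Lions}, Kesavan and Pacella \cite{KP} and Chanillo and Kiessling \cite{CK}, and it is the method of \cite{Esp}.

\subsection{Application}
We apply Theorem \ref{theo1} to the mean field equation
\begin{equation}\label{meanfield}
\cL u_l=V_le^{u_l}\ \text{ in }\Omega,\qquad\Gamma^{-1}\le V_l\le\Gamma,\qquad\int_\Omega V_le^{u_l}\dd x\le\Gamma,
\end{equation}
where $\Omega\subset\R^n$ is open and $\Gamma\ge1$.

\begin{theo}\label{theo4}
Let $2\le m<n$ and $p=n/m$, and let $u_l\in W^{m,p}_{\rm loc}(\Omega)$ satisfy \eqref{meanfield} with $|\nabla V_l|\le\Gamma$. Suppose that $u_l-c_l$ is bounded in $L^1_{\rm loc}(\Omega)$ for some constants $c_l$. Along a subsequence, one of the following holds.

$\mathrm{(i)}$ $u_l$ converges in $C^m_{\rm loc}(\Omega)$.

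$\mathrm{(ii)}$ There is a finite, possibly empty, set $S\subset\Omega$ such that $u_l\to-\infty$ locally uniformly in $\Omega\setminus S$ and $V_le^{u_l}\rightharpoonup\Lambda\sum_{x\in S}\delta_x$. For each $x_0\in S$ there are $x_l\to x_0$ and $\lambda_l\to0$ with
\[
u_l(x_l+\lambda_lx)-u_l(x_l)\to U(x)\quad\text{in }C^m_{\rm loc}(\R^n).
\]
\end{theo}

Results of this type were proved in \cite{BM,LS,Li} for $n=2$, in \cite{EL} for $m=1$ and in \cite{MP} for $n=2m$. Some control of the oscillation is needed already for $n=4$, $m=2$; see \cite{ARS}.

\subsection{Notation}
\begin{itemize}
\item $p'=p/(p-1)$, $\Delta_su=\operatorname{div}(|\nabla u|^{s-2}\nabla u)$, and $\partial^i$ is any derivative of order $i$.
\item $I_\alpha=(-\Delta)^{-\alpha/2}$ is the Riesz potential, and $I_0$ is the identity. We use freely that $I_\alpha$ maps $L^1$ to $L^{n/(n-\alpha),\infty}$, and $L^{s,\infty}$ to $L^{ns/(n-\alpha s),\infty}$ for $1<s<n/\alpha$.
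\item $w^*$ is the radial nonincreasing function whose superlevel sets have the same measures as those of $w$.
\item The constants $C$ and the exponents $L$ may change from line to line.
\end{itemize}

\subsection{Organization of the paper}
Sect.~\ref{sec2} contains the radial lemmas and the proof of Theorem \ref{theo3}. In Sect.~\ref{sec3} we derive local estimates for $\cL$ and compute the mass of a concentration point. Theorem \ref{theo1} is proved in Sect.~\ref{sec4}, Theorem \ref{theo2} in Sect.~\ref{sec5}, and Theorem \ref{theo4} in Sect.~\ref{sec6}.

\section{Radial lemmas and proof of Theorem \ref{theo3}}\label{sec2}

In this section $k,p,\theta,\gamma$ are as in Theorem \ref{theoA}. We write $c=c_{k,\gamma}$, $\nu=\theta+1$ and $\kappa=\nu p'$, so that $\Lambda_0=c^p\kappa^{p-1}$. Functions of $r$ are regarded as functions of $t=\log r$, and $D=\mathrm d/\mathrm dt$. Iterating the identity
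\[
-\Delta_\gamma(r^{-a}w)=r^{-a-2}(a-D)(D+\gamma-1-a)w,
\]
we find $r^k\nabla^k_\gamma w=\pm\cA w$, where $\cA w=cP(D)(-Dw)$ and
\[
P(s)=\prod_{i=1}^{\lfloor (k-1)/2\rfloor}\Big(1-\frac s{2i}\Big)\prod_{i=0}^{\lfloor k/2\rfloor-1}\Big(1+\frac s{\gamma-1-2i}\Big).
\]

By the assumption on $\gamma$, all the numbers $2i$ and $\gamma-1-2i$ in these products are positive. Take independent exponential random variables with these rates. Let $Z$ be the sum of those of the first group minus the sum of those of the second, with $Z=0$ if $k=1$. Define
\[
Kf(t)=\E f(t+Z),\qquad K^*f(t)=\E f(t-Z).
\]
Since $\E e^{sZ}=1/P(s)$ for small $s$, and $P$ has only real nonzero roots, $Kf$ is the only bounded solution of $P(D)g=f$ when $f$ is bounded. In the same way $K^*$ inverts $P(-D)$.

For a continuous distribution function $F$, set
\[
G=K^*F,\qquad\cT F=p'K[G^{p'-1}].
\]
If $T$ has law $F$ and is independent of $Z$, then $G$ is the distribution function of $T+Z$. Hence $H=p'G(T+Z)^{p'-1}$ has the law of the function $p's^{p'-1}$ on $(0,1)$, and
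\begin{equation}\label{meanone}
\E[H\mid T]=\cT F(T),\qquad\int\cT F\dd F=1.
\end{equation}

\begin{lemma}\label{lemmaradial}
Let $Dw$ and $\cA w$ be bounded and continuous, with $\cA w\to0$ as $t\to-\infty$. Suppose that, for some $M>0$,
\[
\int_\R|\cA w|^{p-2}\cA w\,\cA\varphi\dd t=M\int_\R\varphi\dd F,\qquad\varphi\in C_c^\infty(\R).
\]
Then $-Dw=\frac1{p'}(M/c^p)^{p'-1}\,\cT F$.
\end{lemma}

\begin{proof}
For $g=|\cA w|^{p-2}\cA w$, the equation says that $cP(-D)g=MF+C_0$ with a constant $C_0$. As $g$ is bounded, $cg=MG+C_0$. Letting $t\to-\infty$ we get $C_0=0$. Thus $\cA w=(MG/c)^{p'-1}$, and $-Dw=c^{-1}K\cA w$.
\end{proof}

We next reduce the equation to a problem for the distribution function of the mass, namely
\begin{equation}\label{profile}
F''=\nu(1-\cT F)F',\qquad F'>0,\qquad F(-\infty)=0,\qquad F(+\infty)=1.
\end{equation}

\begin{lemma}\label{lemmaequiv}
The formula $e^{u+\nu t}=\Lambda_0F'$ is a bijection between the regular solutions $u$ and the solutions $F$ of \eqref{profile}. For such a pair,
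\begin{equation}\label{Au}
-Du=\nu\,\cT F>0,\qquad\cA u=c\kappa\,G^{p'-1}.
\end{equation}
Moreover, $u(0^+)$ is finite, and there are $u_\infty\in\R$ and $\delta>0$ such that $D^i(u+\kappa t-u_\infty)=O(e^{-\delta t})$ as $t\to+\infty$, for $0\le i\le k$.
\end{lemma}

\begin{proof}
Let $u$ be a regular solution with mass $M$, and let $MF'=e^{u+\nu t}$. By Lemma \ref{lemmaradial}, $F''=(\nu-\lambda\cT F)F'$ with $\lambda=(M/c^p)^{p'-1}/p'$. Both $F'$ and $F''$ are integrable, so $\int F''\dd t=0$. Now \eqref{meanone} gives $\lambda=\nu$, that is, $M=\Lambda_0$.

Conversely, let $F$ solve \eqref{profile} and define $u$ by the formula. Then $-Du=\kappa K[G^{p'-1}]$, which gives \eqref{Au}. Consequently $cP(-D)(\cA u)^{p-1}=\Lambda_0F$, and $u$ is a regular solution.

Finally, $(\log F')'$ tends to $\nu>0$ at $-\infty$ and to $\nu(1-p')<0$ at $+\infty$. Hence $T$, like $Z$, has exponential tails, and $G$ and $\cT F$ approach their limits exponentially. For $i\le k-1=\deg P$, the operator $D^iK$ is a convolution with a measure that has exponential tails. Since $Du+\kappa=\kappa K[1-G^{p'-1}]$, the asymptotics follow.
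\end{proof}

\begin{prop}\label{propexist}
Problem \eqref{profile} has a solution.
\end{prop}

\begin{proof}
Let $Q_1(y)=\nu(y-y^{p'})$, and let $\mathcal Q$ be the set of concave functions on $[0,1]$ with $0\le Q\le Q_1$. These functions are uniformly Lipschitz, so $\mathcal Q$ is convex and compact in $C[0,1]$.

If $Q\in\mathcal Q\setminus\{0\}$, then $Q>0$ in $(0,1)$. The solution of $F'=Q(F)$, $F(0)=1/2$, is therefore a strictly increasing distribution function. Put
\[
\widehat Q(y)=\nu\Big(y-\int_0^y\cT F(F^{-1}(s))\dd s\Big).
\]
This function is concave because $\cT F$ increases, and it vanishes at $0$ and $1$ by \eqref{meanone}. Also
\[
\int_0^y\cT F(F^{-1}(s))\dd s=\E\big[H\,\mathbf 1_{\{F(T)<y\}}\big]\ge\int_0^yp's^{p'-1}\dd s=y^{p'}.
\]
Thus $\widehat Q\in\mathcal Q$. We set $\widehat0=Q_1$.

The map $Q\mapsto\widehat Q$ is continuous. Indeed, if $Q_l\to Q\ne0$, then $F_l\to F$ and $\cT F_l\to\cT F$ uniformly, and $F_l^{-1}\to F^{-1}$ pointwise. If $Q_l\to0$, then $\|F_l'\|_\infty\to0$. In this case $\cT F_l-p'F_l^{p'-1}\to0$ uniformly, so $\widehat Q_l\to Q_1$.

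Schauder's theorem gives a fixed point $Q$, which cannot be $0$. Its distribution function satisfies $F''=Q'(F)F'=\nu(1-\cT F)F'$.
\end{proof}

Call a distribution function $F$ \emph{admissible} if $F'$ is continuous and positive, $|\log F'|\le C(1+|t|)$ and $\int|t|\dd F<\infty$. Solutions of \eqref{profile} are admissible. For admissible $F$ we define the translation invariant free energy
\[
\cF(F)=\int F'\log F'\dd t-\nu\int t\dd F+\nu\int t\dd(G^{p'}).
\]
The following inequality is the key step.

\begin{prop}\label{proptransport}
Let $F_0$ solve \eqref{profile}, let $F$ be admissible, and let $\Psi=F^{-1}\circ F_0$. Then
\[
\cF(F)-\cF(F_0)\ge\int(\Psi'-1-\log\Psi')\dd F_0\ge0.
\]
In particular, $\cF(F)=\cF(F_0)$ if and only if $F$ is a translate of $F_0$.
\end{prop}

\begin{proof}
Let $T_0$ have law $F_0$ and be independent of $Z$. Then $T=\Psi(T_0)$ has law $F$. Put $G_0=K^*F_0$ and
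\[
H_0=p'G_0(T_0+Z)^{p'-1},\qquad H=p'G(T+Z)^{p'-1}.
\]
The variables $H_0$ and $H$ have the same law, and $H$ is an increasing function of $T+Z$. By the Hardy--Littlewood inequality,
\[
\int t\dd(G^{p'})=\E[(T+Z)H]\ge\E[(T+Z)H_0].
\]
On the other hand, $\int t\dd(G_0^{p'})=\E[(T_0+Z)H_0]$. When we subtract, $Z$ cancels, and \eqref{meanone} yields
\[
\int t\dd(G^{p'})-\int t\dd(G_0^{p'})\ge\int(\Psi-t)\,\cT F_0\dd F_0.
\]
From $F'(\Psi)\Psi'=F_0'$ we get
\[
\int F'\log F'\dd t-\int F_0'\log F_0'\dd t=-\int\log\Psi'\dd F_0.
\]
Adding these relations and using \eqref{profile}, we arrive at
\[
\cF(F)-\cF(F_0)\ge-\int\log\Psi'\dd F_0-\int(\Psi-t)F_0''\dd t.
\]
The functions $(\Psi-t)F_0'$ and $(\Psi-t)F_0''$ are integrable. So we may integrate by parts between points tending to $\pm\infty$ along which $(\Psi-t)F'_0\to0$. This gives $-\int(\Psi-t)F_0''\dd t=\int(\Psi'-1)\dd F_0$.
\end{proof}

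\begin{proof}[Proof of Theorem \ref{theo3}]
(a) Existence follows from Proposition \ref{propexist} and Lemma \ref{lemmaequiv}, and a dilation gives $\cU(0^+)=0$. By Proposition \ref{proptransport}, any two solutions of \eqref{profile} have the same free energy, and hence they are translates of each other. Translations in $t$ are dilations in $r$.

\medskip
(b) Let $F_0$ correspond to $\cU$. Put $w=\cU+\varphi$, $J=\int e^{w+\nu t}\dd t$ and $F'=e^{w+\nu t}/J$. Since $\varphi$ is bounded, $F$ is admissible and has exponential tails. We have
\[
\log J=\int w\dd F+\nu\int t\dd(G^{p'})-\cF(F),
\]
and the same identity holds for $\Lambda_0$, $\cU$ and $F_0$. Proposition \ref{proptransport} therefore implies
\[
\log\frac J{\Lambda_0}\le\int\varphi\dd F+\int\cU\dd(F-F_0)-\nu\int(G^{p'}-G_0^{p'})\dd t.
\]

The bounded functions $\varphi$ and $c^{-1}\int_t^\infty K\cA\varphi$ have the same image under $\cA$ and vanish at $+\infty$, so they coincide. Integration by parts then gives
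\[
\int\varphi\dd F=\frac1c\int G\,\cA\varphi\dd t,\qquad\int\cU\dd(F-F_0)=\frac1c\int(G-G_0)\,\cA\cU\dd t.
\]
Hence
\[
\log\frac J{\Lambda_0}\le\int\Big[\Big(\frac{G\,\cA w}c-\nu G^{p'}\Big)-\Big(\frac{G_0\,\cA\cU}c-\nu G_0^{p'}\Big)\Big]\dd t.
\]
By Young's inequality, $Gf/c-\nu G^{p'}\le|f|^p/(p\Lambda_0)$, with equality when $f=c\kappa G^{p'-1}$. In view of \eqref{Au}, this proves the inequality.

If equality holds, then $F$ is a translate of $F_0$. So $w=\cU(\lambda r)+C_0$, and $\varphi(\infty)=0$ forces $C_0=\kappa\log\lambda$. Conversely, for such $w$ the function $\varphi$ satisfies the hypotheses by Lemma \ref{lemmaequiv}, and each step above is an equality.
\end{proof}

\section{Local estimates and the mass of a concentration point}\label{sec3}

From now on $2\le m<n$ and $p=n/m$. We use Sect.~\ref{sec2} with $k=m$ and $\gamma=\theta=n-1$, so that $\Lambda=\sigma\Lambda_0$. Set $j=\lfloor m/2\rfloor$ and $q=n/(2j)$. Then $q'=n/(n-2j)$; moreover $q=p$ for $m$ even and $q=np/(n-p)$ for $m$ odd. To a function $u$ we associate
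\[
z=(-\Delta)^ju,\qquad v=\begin{cases}|z|^{p-2}z&\text{for }m\text{ even},\\-\Delta_pz&\text{for }m\text{ odd},\end{cases}
\]
so that $\cL u=(-\Delta)^jv$. If $u$ is replaced by $u(Rx)$, then $z$, $v$ and $\cL u$ become $R^{2j}z(Rx)$, $R^{n-2j}v(Rx)$ and $R^n(\cL u)(Rx)$.

Suppose $u\in W^{m,p}_{\rm loc}$ and $\cL u=Ve^u$ with $V$ bounded. By Trudinger's inequality $e^u\in L^s_{\rm loc}$ for all $s<\infty$, and thus $v\in C^1$. Then $z\in C^{0,\alpha}$ for $m$ even, and $z\in C^{1,\alpha}$ for $m$ odd by \cite{Serrin,DiB,Tol}. Schauder's estimates give $u\in C^{m,\alpha}$. So all the solutions considered below are of class $C^m$.

The next lemma replaces the Green representation of the linear theory.

\begin{lemma}\label{lemmaapriori}
Let $u\in C^m(\overline{B_3})$ satisfy $\cL u=\rho$ in $B_3$, with $\rho\ge0$ bounded. Put $A=\|u\|_{L^1(B_3)}+\|\rho\|_{L^1(B_3)}^{1/(p-1)}$. Then, with $C=C(m,n)$,
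\begin{gather*}
\|v-I_{2j}(\rho\mathbf 1_{B_3})\|_{L^\infty(B_2)}\le CA^{p-1},\\
\|z\|_{L^{q,\infty}(B_{3/2})}+\|\nabla u\|_{L^{n,\infty}(B_1)}\le CA.
\end{gather*}
\end{lemma}

\begin{proof}
By homogeneity we may take $A=1$. Let $v_0=I_{2j}(\rho\mathbf 1_{B_3})$ and $h=v-v_0$. Then $\|v_0\|_{L^{q',\infty}}\le C$ and $\Delta^jh=0$ in $B_3$. By Pizzetti's formula, there is a fixed radial $\chi\in C_c^\infty(B_1)$ such that $h=h*\chi_\varepsilon$ wherever the right side is defined. Here $\chi_\varepsilon=\varepsilon^{-n}\chi(\cdot/\varepsilon)$.

For $9/4\le r<r'\le5/2$, write $d=r'-r$ and $r_1=r+d/3$. We use the iteration lemma \cite[Lemma 6.1]{Giusti}: if a bounded function $N\ge0$ satisfies
\begin{equation}\label{iter}
N(r)\le\tfrac12N(r')+Cd^{-L}
\end{equation}
for all such $r,r'$, then $N(9/4)\le C$.

\medskip
\noindent\textbf{Case $m$ even:} Let $N(r)=\sup_{B_r}|h|$. Here $z=|v|^{p'-2}v$ and $q'=p'$. Distinguishing whether or not $v_0\le|h|/2$, we see that
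\[
|h|^{p'}\le Czh+Cv_0^{p'-1}|h|.
\]
Take a cutoff $\eta$ equal to $1$ in $B_{r_1}$ and supported in $B_{r+2d/3}$. Then
\[
\int\eta zh\dd x=\int u(-\Delta)^j(\eta h)\dd x\le Cd^{-m}N(r').
\]
Since $\int_{B_3}v_0^{p'-1}\dd x\le C$, we obtain
\[
N(r)^{p'}\le Cd^{-n}\int_{B_{r_1}}|h|^{p'}\dd x\le Cd^{-L}N(r').
\]
Young's inequality gives \eqref{iter}. Thus $|h|\le C$ and $|z|\le C(1+v_0^{p'-1})$ in $B_2$, which also bounds $z$ in $L^{p,\infty}(B_2)$.

\medskip
\noindent\textbf{Case $m$ odd:} Let $s=\max\{1,p-1\}$. Choose $\delta\in(0,1)$ so small that $a=q(1-\delta/p)$ satisfies $a>p$ and $a\ge\delta s/(p-s)$. Put
\[
Y=1+|z|,\qquad N(r)=\|Y^{1-\delta/p}\|_{W^{1,p}(B_r)}^{p/(p-\delta)},\qquad y=\|Y\|_{L^p(B_{r_1})}.
\]
Note that $N\ge1/C$. The Sobolev and H\"older inequalities give
\[
\|Y\|_{L^a(B_r)}+\|\nabla z\|_{L^s(B_r)}\le CN(r).
\]
From $h=(-\Delta_pz-v_0)*\chi_{d/3}$ it follows that
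\begin{equation}\label{hbound}
\sup_{B_{r_1}}|h|\le Cd^{-n-1}N(r')^{p-1}.
\end{equation}

Now test $-\Delta_pz=v_0+h$ with $\eta^p\operatorname{sgn}(z)(Y^{1-\delta}-1)$, where $\eta=1$ in $B_r$ and $\eta$ is supported in $B_{r_1}$. Since $a/(1-\delta)>q$, we have $\int_{B_{r_1}}v_0Y^{1-\delta}\dd x\le CN(r')^{1-\delta}$. Together with \eqref{hbound}, this gives
\[
N(r)^{p-\delta}\le Cd^{-p}y^{p-\delta}+CN(r')^{1-\delta}+Cd^{-n-1}N(r')^{p-1}y^{1-\delta}.
\]
By Young's inequality,
\begin{equation}\label{Ny}
N(r)\le\tfrac14N(r')+Cd^{-L}y+C.
\end{equation}
Mollifying $z=(-\Delta)^ju$ at the scale $\varepsilon d/3$, we find
\[
\|z\|_{L^1(B_{r_1})}\le C\varepsilon N(r')+C(\varepsilon d)^{-2j},\qquad0<\varepsilon<1.
\]
Interpolation between $L^1$ and $L^a$ then yields $y\le\tau N(r')+C(\tau d)^{-L}$ for all $\tau\in(0,1)$. With $\tau$ a small multiple of a power of $d$, inequality \eqref{Ny} becomes \eqref{iter}. Hence $\|z\|_{L^a(B_2)}\le C$ and $\|\nabla z\|_{L^s(B_{9/4})}\le C$. The argument for \eqref{hbound} now shows that $|h|\le C$ in $B_2$.

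To reach the exponent $q$, let $\psi=(4-|x|^2)^{-L}$ with $p(1+1/L)\le a$, and let $\zeta=(|z|-\psi)_+$. Then $\zeta$ has compact support in $B_2$, and
\[
\int_{\{\zeta>0\}}|\nabla\psi|^p\dd x\le C\int_{B_2}Y^a\dd x\le C.
\]
Write $e(\lambda)=|\{\zeta>\lambda\}|$. We test the equation with $\operatorname{sgn}(z)\min\{(\zeta-\lambda)_+,\lambda\}$. Using Sobolev's inequality and $\|v\|_{L^{q',\infty}(B_2)}\le C$, we get
\[
\big(\lambda\,e(2\lambda)^{1/q}\big)^p\le C\int_{\{\lambda<\zeta<2\lambda\}}|\nabla\zeta|^p\dd x\le C\lambda\,e(\lambda)^{1/q}+C.
\]
Thus the finite number $b=\sup_\lambda\lambda e(\lambda)^{1/q}$ satisfies $b^p\le Cb+C$. This bounds $z$ in $L^{q,\infty}(B_{3/2})$.

\medskip
In both cases, $u-I_{2j}(z\mathbf 1_{B_{3/2}})$ is polyharmonic in $B_{3/2}$ and bounded in $L^1(B_{3/2})$. The gradient of the potential is at most $CI_{2j-1}(|z|\mathbf 1_{B_{3/2}})$, which is bounded in $L^{n,\infty}$. This proves the estimate for $\nabla u$.
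\end{proof}

\begin{lemma}\label{lemmacompact}
In Lemma \ref{lemmaapriori}, suppose that $\|u\|_{L^1(B_3)}\le\Gamma$ and $\rho\le\Gamma$. Then $\|u\|_{C^{m,\alpha}(B_1)}\le C(m,n,\Gamma)$ for some $\alpha=\alpha(m,n)>0$.
\end{lemma}

\begin{proof}
By Lemma \ref{lemmaapriori}, $v$ is bounded in $C^1(B_{3/2})$. For $m$ even, $z$ is then bounded in $C^{0,\alpha}(B_{3/2})$. For $m$ odd, $z$ is bounded in $L^p(B_{3/2})$, and hence in $C^{1,\alpha}(B_{5/4})$ by \cite{Serrin,DiB,Tol}. It remains to apply Schauder's estimates to $(-\Delta)^ju=z$.
\end{proof}

Let $\cS(\Gamma;\Omega)$ be the class of solutions of \eqref{meanfield} that also satisfy
\[
\fint_B\Big|u-\fint_Bu\Big|\dd x\le\Gamma\quad\text{for every ball }B\subset\Omega.
\]
This class is preserved by the rescalings $u(x_0+Rx)+n\log R$. By Poincar\'e's inequality, the last condition follows from a bound for $\nabla u$ in $L^{n,\infty}(\Omega)$, after increasing $\Gamma$.

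\begin{lemma}\label{lemmaeps}
There is $\varepsilon_0=\varepsilon_0(m,n,\Gamma)>0$ with the following property. If $u\in\cS(\Gamma;B_2)$ and $\int_{B_2}Ve^u\dd x\le\varepsilon_0$, then $\sup_{B_{1/2}}e^u\le C\int_{B_2}e^u\dd x$.
\end{lemma}

\begin{proof}
Let $x_0$ maximize $(1-|x|)e^{u(x)/n}$ on $\overline{B_1}$, and let $\lambda=e^{-u(x_0)/n}$. Suppose the maximum is at least $6$. Then $w=u(x_0+\lambda x)+n\log\lambda$ satisfies $w(0)=0$ and $w\le n\log2$ in $B_3$. Lemma \ref{lemmacompact}, applied to $w$ minus its mean, gives $|\nabla w|\le C$ in $B_1$. So $\int_{B_2}Ve^u\dd x\ge1/C$, which is impossible for small $\varepsilon_0$.

Hence $u\le n\log24$ in $B_{3/4}$. By Lemma \ref{lemmacompact}, $|\nabla u|\le C$ in $B_{1/2}$, and the claim follows.
\end{proof}

We can now compute the mass of a concentration point. For $M>0$, set
\[
\kappa_M=\big(M/(\sigma c^p)\big)^{p'-1},\qquad\text{so that }\kappa_\Lambda=np'.
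\]

\begin{prop}\label{propmass}
Let $u_l\in\cS(\Gamma;B_{R_l})$, with $R_l\to\infty$ and $|\nabla V_l|\le\Gamma$. Suppose $\rho_l=V_le^{u_l}\rightharpoonup M\delta_0$ in $\R^n$, with $M>0$. Then $M=\Lambda$, and $x\cdot\nabla u_l\to-np'$ locally uniformly in $\R^n\setminus\{0\}$.
\end{prop}

\begin{proof}
By Lemma \ref{lemmaeps}, $\rho_l\to0$ locally uniformly in $\R^n\setminus\{0\}$. We apply Lemma \ref{lemmacompact} on the balls $B_{|x|/2}(x)$. Along a subsequence, $u_l-\fint_{B_1}u_l$ converges in $C^m_{\rm loc}(\R^n\setminus\{0\})$ to a function $u$ with $|\partial^iu|\le C|x|^{-i}$ for $1\le i\le m$.

We claim that $u-u_0$ is constant, where $u_0=-\kappa_M\log|x|$. Since $\cA u_0=c\kappa_M$, every radial $\eta\in C_c^\infty(\R^n)$ satisfies
\begin{equation}\label{fund}
\int|\nabla^mu_0|^{p-2}\nabla^mu_0\cdot\nabla^m\eta\dd x=\sigma(c\kappa_M)^{p-1}\int\cA\eta\dd t=M\eta(0).
\end{equation}
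The function $v$ associated to $u_0$ is a multiple of $|x|^{2j-n}$, so by \eqref{fund} it equals $MI_{2j}\delta_0$. On the other hand, Lemma \ref{lemmaapriori} on $B_{3R}$ gives
\[
|v_l-I_{2j}(\rho_l\mathbf 1_{B_{3R}})|\le CR^{2j-n}\quad\text{in }B_{2R}.
\]
Letting $l\to\infty$ and then $R\to\infty$, we see that $u$ and $u_0$ have the same $v$ in $\R^n\setminus\{0\}$. For $m$ even this means that $z=z_0:=(-\Delta)^ju_0$.

For $m$ odd we know that $\Delta_pz=\Delta_pz_0$ away from the origin and that $|z|\le C|x|^{-2j}$. Write $-r^{n-1}|z_0'|^{p-2}z_0'=br^{2j}$. Let $z_\pm$ be the radial functions vanishing at infinity with
\[
-r^{n-1}|z_\pm'|^{p-2}z_\pm'=br^{2j}\pm\varepsilon.
\]
They solve the same equation as $z$. Near the origin they behave like a positive multiple of $\pm r^{-(n-p)/(p-1)}$, and $(n-p)/(p-1)=2jp'>2j$. The comparison principle on large annuli gives $z_--\varepsilon\le z\le z_++\varepsilon$. Letting $\varepsilon\to0$, we again obtain $z=z_0$.

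Thus $\Delta^j(u-u_0)=0$ in $\R^n\setminus\{0\}$, and $u-u_0=O(1+|\log|x||)$. As $2j<n$, the singularity is removable, and Liouville's theorem proves the claim.

Next we derive a Pohozaev identity. Fix a radial $\eta\in C_c^\infty(\R^n)$ with $\eta\ge0$ and $\eta=1$ near the origin. Let $w=u_l$, $w_\lambda(x)=w(\lambda x)$, $W=|\nabla^mw|^{p-2}\nabla^mw$ and $X=x\cdot\nabla$. We test the equation with $\eta(w_\lambda-w)$. By convexity and the relation $mp=n$,
\begin{align*}
\int\rho_l\eta(w_\lambda-w)\dd x\le{}&\frac1p\int\big(\eta(x/\lambda)-\eta(x)\big)|\nabla^mw|^p\dd x\\
&+\int W\cdot[\nabla^m,\eta](w_\lambda-w)\dd x.
\end{align*}
The commutator has order $m-1$, and its coefficients are supported in $\operatorname{supp}\nabla\eta$. Divide by $\lambda-1$ and let $\lambda\to1$ from both sides. The result is
\[
\int\rho_l\,\eta\,Xw\dd x=-\frac1p\int(X\eta)|\nabla^mw|^p\dd x+\int W\cdot[\nabla^m,\eta]Xw\dd x.
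\]
The left side equals $-\int e^{u_l}\operatorname{div}(x\eta V_l)\dd x$, which tends to $-nM$. On the right side we may pass to the limit, where $Xu=-\kappa_M$. The first term tends to $\sigma(c\kappa_M)^p/p=\kappa_MM/p$. The second tends to $-\kappa_MM$ by \eqref{fund}. Therefore $\kappa_M=np'$, that is, $M=\Lambda$. The limit of $x\cdot\nabla u_l$ does not depend on the subsequence, so the whole sequence converges.
\end{proof}

\section{Classification of solutions and proof of Theorem \ref{theo1}}\label{sec4}

We begin with the radial solution of $\cL u=\rho$. Let $\rho\not\equiv0$ be continuous, radial, nonincreasing and integrable, with mass $M$. Put $\widetilde v=I_{2j}\rho$. For $m$ even let $\widetilde z=\widetilde v^{p'-1}$. For $m$ odd let $\widetilde z$ be the radial $C^1$ solution of $-\Delta_p\widetilde z=\widetilde v$ that vanishes at infinity. In both cases $\widetilde z$ is positive and strictly decreasing. Finally, let $\widetilde u$ be a radial $C^2$ solution of $-\Delta\widetilde u=I_{2j-2}\widetilde z$.

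\begin{lemma}\label{lemmapot}
We have $\cL\widetilde u=\rho$ in $\R^n$ and $-D\widetilde u=(\kappa_M/p')\,\cT F$, where $F(t)=M^{-1}\int_{B_{e^t}}\rho\dd x$.
\end{lemma}

\begin{proof}
The equation holds by construction. Being radial, nonincreasing and in $L^{q',\infty}$, the function $\widetilde v$ is at most $Cr^{2j-n}$. It follows that $\widetilde z\le Cr^{-2j}$, $|\nabla^m\widetilde u|\le Cr^{-m}$ and $-\Delta\widetilde u\le Cr^{-2}$. Thus $D\widetilde u$ and $\cA\widetilde u$ are bounded. Since $\nabla^m\widetilde u$ is continuous, $\cA\widetilde u\to0$ as $r\to0$. So Lemma \ref{lemmaradial} applies, with $M/\sigma$ in place of $M$.
\end{proof}

We shall use Talenti's comparison theorem \cite{Tal1,Tal2} in the following form. Let $s>1$, and let $w\in C^1(\R^n)$ satisfy $-\Delta_sw=f\ge0$. Suppose that $\{w>\tau\}$ is bounded for every $\tau>\inf w$. Then $w^*$ is locally Lipschitz and
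\begin{equation}\label{talenti}
-(w^*)'(r)\le\Big(r^{1-n}\int_0^rf^*(\varrho)\varrho^{n-1}\dd\varrho\Big)^{1/(s-1)}\quad\text{a.e.}
\end{equation}
Suppose in addition that $w\ge0$ vanishes at infinity. Integrating \eqref{talenti}, we see that $w^*$ lies below the decaying radial solution with datum $f^*$.

The next lemma shows that \eqref{growth} forces the signs needed to apply \eqref{talenti}.

\begin{lemma}\label{lemmanormal}
Let $u$ satisfy \eqref{liouville} and \eqref{growth}. Then
\[
v=I_{2j}e^u,\qquad0\le z\le Cv^{q'/q},\qquad-\Delta u=I_{2j-2}z,\qquad\nabla u\in L^{n,\infty}(\R^n).
\]
\end{lemma}

\begin{proof}
Let $A_R=1+\fint_{B_{3R}}|u|\dd x=o(R^2)$. Rescaling Lemma \ref{lemmaapriori}, we get
\[
\sup_{B_{2R}}|v-I_{2j}(e^u\mathbf 1_{B_{3R}})|\le CR^{2j-n}A_R^{p-1},\qquad\|z\|_{L^{q,\infty}(B_R)}\le CA_R.
\]
Since $n-2j\ge m(p-1)\ge2(p-1)$, the first bound tends to zero. Hence $v=I_{2j}e^u$. For $m$ even, $z=v^{p'-1}=v^{q'/q}$.

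For $m$ odd, $q>p$, and the second bound gives
\[
\Big(\fint_{B_R}|z|^p\dd x\Big)^{1/p}\le CR^{-2j}A_R\to0.
\]
The negative part of $z$ is a subsolution of the $p$-Laplace equation, so it vanishes by the local boundedness estimate \cite{Serrin}. Thus $z\ge0$ and $\inf z=0$. Under these conditions, the estimate of Kilpel\"ainen and Mal\'y \cite[Theorem 1.6]{KM} reads
\[
z(x)\le C\int_0^\infty\Big(r^{p-n}\int_{B_r(x)}v\dd y\Big)^{1/(p-1)}\frac{\mathrm dr}r.
\]
As $v$ is superharmonic and belongs to $L^{q',\infty}$, we have $\int_{B_r(x)}v\dd y\le C\min\{r^nv(x),r^{2j}\}$. Split the integral where $r^{2j-n}=v(x)$, and use $n-p=2jp$. This yields $z\le Cv^{2j/(n-2j)}=Cv^{q'/q}$.

In both cases $z\in L^{q,\infty}(\R^n)$. Let $\Phi$ be the kernel of $I_{2j}$, and set
\[
w(x)=\int\big(\Phi(x-y)-\Phi(y)\mathbf 1_{\{|y|>1\}}\big)z(y)\dd y.
\]
Then $-\Delta w=I_{2j-2}z$ and $|\nabla w|\le CI_{2j-1}z\in L^{n,\infty}$. In particular $\fint_{B_R}|w|\dd x=O(\log R)$. The function $u-w$ is polyharmonic, so by \eqref{growth} it is affine, say $a\cdot x+a_0$. If $a\ne0$, the mean of $u$ over $B_{R/2}(Ra/|a|)$ is $|a|R+O(\log R)$. By Jensen's inequality this contradicts $e^u\in L^1$. Hence $u-w$ is constant.
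\end{proof}

\begin{proof}[Proof of Theorem \ref{theo1}]
(a) Let $U(x)=\cU(|x|)$, with $\cU$ from Theorem \ref{theo3}. Apply Lemma \ref{lemmapot} to $\rho=e^U$, whose mass is $\Lambda$. By \eqref{Au}, $D\widetilde u=DU$. So $U-\widetilde u$ is constant, and $U$ solves \eqref{liouville} across the origin. The expansion \eqref{asym} follows from Lemma \ref{lemmaequiv}.

\medskip
(b) By Lemma \ref{lemmanormal}, $u\in\cS(\Gamma;\R^n)$ for some $\Gamma$. We apply Proposition \ref{propmass} to $u(Rx)+n\log R$ with $R\to\infty$. It gives
\[
\int_{\R^n}e^u\dd x=\Lambda,\qquad x\cdot\nabla u(x)\to-np'\quad\text{as }|x|\to\infty.
\]
Hence $e^u\le C(1+|x|)^{-n-\delta}$ for some $\delta>0$. Consequently $v\le C(1+|x|)^{2j-n}$ and $z\le C(1+|x|)^{-2j}$. In particular, the functions $I_{2i}e^u$ with $1\le i\le j$ and $I_{2i}z$ with $0\le i<j$ vanish at infinity.

Let $\widetilde v,\widetilde z,\widetilde u,F$ be as in Lemma \ref{lemmapot} for $\rho=e^{u^*}$. Repeated use of \eqref{talenti} gives, in turn,
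\[
v^*\le\widetilde v,\qquad z^*\le\widetilde z,\qquad(-\Delta u)^*\le-\Delta\widetilde u,\qquad-Du^*\le-D\widetilde u\ \text{ a.e.}
\]
We integrate both sides of the last inequality against $\mathrm dF$. Since the mass is $\Lambda$, Lemma \ref{lemmapot} and \eqref{meanone} give
\[
\int(-D\widetilde u)\dd F=n.
\]
On the other hand, $F'=\sigma e^{u^*+nt}/\Lambda$ vanishes at $\pm\infty$, so
\[
\int(-Du^*)\dd F=n-\int F''\dd t=n.
\]
Therefore $u^*-\widetilde u$ is constant. Thus $u^*$ is a regular solution, and $u^*(x)=U(\lambda x)+n\log\lambda$ by Theorem \ref{theo3}.

It remains to show that $u$ is a translate of $u^*$. For a level $\tau<\max u$, let $r$ be defined by $u^*(r)=\tau$. For a.e.\ $\tau$, the equation and the coarea formula give
\begin{gather*}
\int_{\{u=\tau\}}|\nabla u|=\int_{\{u>\tau\}}(-\Delta u)\dd x\le\int_{B_r}(-\Delta\widetilde u)\dd x=\sigma r^{n-1}|\widetilde u'(r)|,\\
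\int_{\{u=\tau\}}\frac1{|\nabla u|}\le-\frac{\mathrm d}{\mathrm d\tau}|\{u>\tau\}|=\frac{\sigma r^{n-1}}{|\widetilde u'(r)|}.
\end{gather*}
By the Cauchy--Schwarz inequality, the perimeter of $\{u>\tau\}$ is at most $\sigma r^{n-1}$. The isoperimetric inequality forces equality throughout. So, for a.e.\ $\tau$, the set $\{u>\tau\}$ is a ball of radius $r$ up to a null set, and $|\nabla u|=|\widetilde u'(r)|$ a.e.\ on $\{u=\tau\}$.

By the coarea formula, the continuous function $\varrho=(u^*)^{-1}\circ u$ satisfies $|\nabla\varrho|\le1$ a.e.\ in $\{\varrho>0\}$, where it is of class $C^1$. Hence $\varrho$ is $1$-Lipschitz. Consider two of the balls, $B_{r_1}(x_1)\subset B_{r_2}(x_2)$. Their boundaries are at distance $r_2-r_1-|x_1-x_2|$, and $\varrho$ takes the values $r_1$ and $r_2$ on them. Thus $x_1=x_2$. All the balls have the same centre, which completes the proof.
\end{proof}

\section{Onofri inequality for higher derivatives}\label{sec5}

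In this section we deduce Theorem \ref{theo2} from its radial version. For $\varphi\in\mathcal D$, a cutoff argument and \eqref{asym} give
\[
\int|\nabla^mU|^{p-2}\nabla^mU\cdot\nabla^m\varphi\dd x=\Lambda\int\varphi\dd\mu.
\]
So, with $w=U+\varphi$, inequality \eqref{onofri} is equivalent to
\begin{equation}\label{onofri2}
\log\frac{\int e^w\dd x}{\int e^U\dd x}\le\frac1{p\Lambda}\int\big(|\nabla^mw|^p-|\nabla^mU|^p\big)\dd x.
\end{equation}

\begin{proof}[Proof of Theorem \ref{theo2}]
Both sides of \eqref{onofri2} pass to the limit when $\varphi$ is cut off at infinity and then mollified. For the left side one uses Trudinger's inequality. Hence we may assume that $\varphi\in C_c^\infty(B_R)$.

Let $z=(-\Delta)^jw$ and $z_U=(-\Delta)^jU$. For $0<\varepsilon<z_U(R)$, put
\[
\widehat z=\max\big\{|z|,\min\{z_U,\varepsilon\}\big\}.
\]
Then $\widehat z=\max\{|z|,\varepsilon\}$ in $B_R$ and $\widehat z=z_U$ outside $B_R$. Also $\widehat z^{\,*}=z_U$ on $\{z_U<\varepsilon\}$. Define
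\[
\widehat w=U+I_{2j}(\widehat z-z_U),\qquad\widetilde w=U+I_{2j}(\widehat z^{\,*}-z_U).
\]
Since $\varphi=I_{2j}(z-z_U)$, we have $w\le\widehat w$. Moreover, $-\Delta\widehat w=I_{2j-2}\widehat z$ and $-\Delta\widetilde w=I_{2j-2}\widehat z^{\,*}$. Repeated use of \eqref{talenti} gives $-(\widehat w^*)'\le-\widetilde w'$. Both $\widehat w^*$ and $\widetilde w$ equal $U+o(1)$ at infinity, so $\widehat w^*\le\widetilde w$. Therefore
\[
\int e^w\dd x\le\int e^{\widetilde w}\dd x.
\]

Next we compare the energies on the ball $\{z_U>\varepsilon/2\}$, outside which they agree. We use equimeasurability for $m$ even and the P\'olya--Szeg\H o inequality for $m$ odd. This gives
\[
\int\big(|\nabla^m\widetilde w|^p-|\nabla^mU|^p\big)\dd x\le\int\big(|\nabla^mw|^p-|\nabla^mU|^p\big)\dd x+\varepsilon^p|B_R|.
\]
The radial function $\widetilde w-U$ is bounded and vanishes at infinity, and $\nabla^m(\widetilde w-U)$ is bounded with compact support. Theorem \ref{theo3}(b) thus proves \eqref{onofri2} for $\widetilde w$. Letting $\varepsilon\to0$, we obtain it for $w$.

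Suppose that equality holds for some $\varphi\in\mathcal D$. Taking the first variation, we find $\cL w=\Lambda e^w/\int e^w\dd x$. By Theorem \ref{theo1}, $w=U(\lambda(x-x_0))+C_0$. Since $\varphi\to0$ at infinity, \eqref{asym} gives $C_0=np'\log\lambda$.

Conversely, let $w$ be of this form. Then $w-U\in\mathcal D$ by \eqref{asym}. Inequality \eqref{onofri2} remains true when $U$ is translated, dilated or shifted by a constant. So it also holds with the roles of $U$ and $w$ exchanged, and equality follows.
\end{proof}

\section{Application to the mean field equation}\label{sec6}

We combine Proposition \ref{propmass}, which determines the mass of a blow-up point, with Theorem \ref{theo1}, which determines its profile.

\begin{proof}[Proof of Theorem \ref{theo4}]
By Lemma \ref{lemmaapriori}, $\nabla u_l$ is bounded in $L^{n,\infty}_{\rm loc}(\Omega)$. So each point has a neighbourhood $B$ such that $u_l\in\cS(\Gamma';B)$, with $\Gamma'$ independent of $l$. Along a subsequence, $V_le^{u_l}$ converges weakly to a measure $\omega$. Let $S$ be the set of its atoms.

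Let $x_0\in S$ have mass $M$, and let $r_i\to0$ be any sequence. The rescalings of $\omega$ around $x_0$ at the scales $r_i$ converge to $M\delta_0$. Hence, for all $l_i$ increasing fast enough, the functions
\begin{equation}\label{rescaled}
u_{l_i}(x_0+r_ix)+n\log r_i
\end{equation}
satisfy the hypotheses of Proposition \ref{propmass}. Thus $M=\Lambda$, and $S$ is finite.

By Lemmas \ref{lemmaeps} and \ref{lemmacompact}, a subsequence of $u_l-c_l$ converges in $C^m_{\rm loc}(\Omega\setminus S)$ to a function $u$. The bound on the mass shows that $c_l$ is bounded above. We may therefore assume that $c_l$ either converges or tends to $-\infty$.

Suppose first that $c_l$ converges. Then $e^u\in L^1(\Omega)$ by Fatou's lemma. If there is a point $x_0\in S$, we may also require in \eqref{rescaled} that $|\nabla u_{l_i}-\nabla u|\le1$ on $\partial B_{r_i}(x_0)$. As the sequence $r_i$ is arbitrary, Proposition \ref{propmass} gives $(x-x_0)\cdot\nabla u\to-np'$ as $x\to x_0$. Then $e^u\ge|x-x_0|^{-n}$ near $x_0$, a contradiction. So $S$ is empty and (i) holds.

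Suppose now that $c_l\to-\infty$. Then $u_l\to-\infty$ locally uniformly in $\Omega\setminus S$, and $\omega=\Lambda\sum_{x\in S}\delta_x$. For $x_0\in S$, let $x_l$ be a maximum point of $u_l$ in a small closed ball around $x_0$. Then $x_l\to x_0$ and $u_l(x_l)\to\infty$. Define $\lambda_l$ by $\lambda_l^nV_l(x_l)e^{u_l(x_l)}=1$, and put
\[
w_l(x)=u_l(x_l+\lambda_lx)-u_l(x_l).
\]
On balls exhausting $\R^n$, the functions $w_l$ are nonpositive and have uniformly bounded mean oscillation. They solve $\cL w_l=(1+o(1))e^{w_l}$ locally uniformly. By Lemma \ref{lemmacompact}, a subsequence converges in $C^m_{\rm loc}(\R^n)$ to a solution $w$ of \eqref{liouville} with $w\le w(0)=0$. This solution has bounded mean oscillation, so it satisfies \eqref{growth}. Theorem \ref{theo1} gives $w=U$, and (ii) follows.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Adams} D.~R. Adams, \emph{A sharp inequality of J. Moser for higher order derivatives}, Ann. of Math. (2) \textbf{128} (1988), 385--398.

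\bibitem{ARS} Adimurthi, F.~Robert and M.~Struwe, \emph{Concentration phenomena for Liouville's equation in dimension four}, J. Eur. Math. Soc. \textbf{8} (2006), 171--180.

\bibitem{ABG} M.~Agueh, S.~Boroushaki and N.~Ghoussoub, \emph{A dual Moser--Onofri inequality and its extensions to higher dimensional spheres}, arXiv:1501.01267.

\bibitem{Beckner} W.~Beckner, \emph{Sharp Sobolev inequalities on the sphere and the Moser--Trudinger inequality}, Ann. of Math. (2) \textbf{138} (1993), 213--242.

\bibitem{BCM} N.~Borgia, S.~Cingolani and G.~Mancini, \emph{On the equivalence between an Onofri-type inequality by Del Pino--Dolbeault and the sharp logarithmic Moser--Trudinger inequality}, arXiv:2408.04335.

\bibitem{BM} H.~Brezis and F.~Merle, \emph{Uniform estimates and blow-up behavior for solutions of $-\Delta u=V(x)e^u$ in two dimensions}, Comm. Partial Differential Equations \textbf{16} (1991), 1223--1253.

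\bibitem{CaCa} V.~Calvez and J.~A. Carrillo, \emph{Refined asymptotics for the subcritical Keller--Segel system and related functional inequalities}, Proc. Amer. Math. Soc. \textbf{140} (2012), 3515--3530.

\bibitem{CaLo} E.~Carlen and M.~Loss, \emph{Competing symmetries, the logarithmic HLS inequality and Onofri's inequality on $S^n$}, Geom. Funct. Anal. \textbf{2} (1992), 90--104.

\bibitem{CC} S.-Y.~A. Chang and W.~Chen, \emph{A note on a class of higher order conformally covariant equations}, Discrete Contin. Dynam. Systems \textbf{7} (2001), 275--281.

\bibitem{CK} S.~Chanillo and M.~K.-H. Kiessling, \emph{Rotational symmetry of solutions of some nonlinear problems in statistical mechanics and in geometry}, Comm. Math. Phys. \textbf{160} (1994), 217--238.

\bibitem{CD} W.~Chen and S.~Deng, \emph{Sharp Adams concentration levels on smooth bounded domains and optimal stability powers on balls}, arXiv:2612.46796.

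\bibitem{CL} W.~Chen and C.~Li, \emph{Classification of solutions of some nonlinear elliptic equations}, Duke Math. J. \textbf{63} (1991), 615--622.

\bibitem{DM} A.~DelaTorre and G.~Mancini, \emph{Improved Adams-type inequalities and their extremals in dimension $2m$}, arXiv:1711.00892.

\bibitem{dPD} M.~del Pino and J.~Dolbeault, \emph{The Euclidean Onofri inequality in higher dimensions}, Int. Math. Res. Not. (2013), 3600--3611.

\bibitem{OM} J.~F. de Oliveira and A.~C. Macedo, \emph{Estimate for concentration level of the Adams functional and extremals for Adams-type inequality}, arXiv:2106.06760.

\bibitem{DiB} E.~DiBenedetto, \emph{$C^{1+\alpha}$ local regularity of weak solutions of degenerate elliptic equations}, Nonlinear Anal. \textbf{7} (1983), 827--850.

\bibitem{DLP} J.~M. do \'O, G.~Lu and R.~Ponciano, \emph{Sharp Sobolev and Adams--Trudinger--Moser embeddings on weighted Sobolev spaces and their applications}, arXiv preprint (2023).

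\bibitem{Esp} P.~Esposito, \emph{A classification result for the quasi-linear Liouville equation}, Ann. Inst. H. Poincar\'e C Anal. Non Lin\'eaire \textbf{35} (2018), 781--801.

\bibitem{EL} P.~Esposito and M.~Lucia, \emph{Harnack inequalities and quantization properties for the $n$-Liouville equation}, Calc. Var. Partial Differential Equations \textbf{63} (2024).

\bibitem{Giusti} E.~Giusti, \emph{Direct Methods in the Calculus of Variations}, World Scientific, 2003.

\bibitem{KP} S.~Kesavan and F.~Pacella, \emph{Symmetry of positive solutions of a quasilinear elliptic equation via isoperimetric inequalities}, Appl. Anal. \textbf{54} (1994), 27--37.

\bibitem{KM} T.~Kilpel\"ainen and J.~Mal\'y, \emph{The Wiener test and potential estimates for quasilinear elliptic equations}, Acta Math. \textbf{172} (1994), 137--161.

\bibitem{LiSun} J.~Li and W.~Sun, \emph{A dual variational principle for the Moser--Trudinger inequality: existence, uniqueness and stability of extremals}, arXiv:2610.25375.

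\bibitem{Li} Y.~Y. Li, \emph{Harnack type inequality: the method of moving planes}, Comm. Math. Phys. \textbf{200} (1999), 421--444.

\bibitem{LS} Y.~Y. Li and I.~Shafrir, \emph{Blow-up analysis for solutions of $-\Delta u=Ve^u$ in dimension two}, Indiana Univ. Math. J. \textbf{43} (1994), 1255--1270.

\bibitem{Lin} C.-S. Lin, \emph{A classification of solutions of a conformally invariant fourth order equation in $\R^n$}, Comment. Math. Helv. \textbf{73} (1998), 206--231.

\bibitem{Lions} P.-L. Lions, \emph{Two geometrical properties of solutions of semilinear problems}, Applicable Anal. \textbf{12} (1981), 267--272.

\bibitem{LY} G.~Lu and Y.~Yang, \emph{Adams' inequalities for bi-Laplacian and extremal functions in dimension four}, Adv. Math. \textbf{220} (2009), 1135--1170.

\bibitem{Mar} L.~Martinazzi, \emph{Classification of solutions to the higher order Liouville's equation on $\R^{2m}$}, Math. Z. \textbf{263} (2009), 307--329.

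\bibitem{MP} L.~Martinazzi and M.~Petrache, \emph{Asymptotics and quantization for a mean-field equation of higher order}, Comm. Partial Differential Equations \textbf{35} (2010), 443--464.

\bibitem{McCann} R.~J. McCann, \emph{A convexity principle for interacting gases}, Adv. Math. \textbf{128} (1997), 153--179.

\bibitem{Moser} J.~Moser, \emph{A sharp form of an inequality by N. Trudinger}, Indiana Univ. Math. J. \textbf{20} (1971), 1077--1092.

\bibitem{Onofri} E.~Onofri, \emph{On the positivity of the effective action in a theory of random surfaces}, Comm. Math. Phys. \textbf{86} (1982), 321--326.

\bibitem{Serrin} J.~Serrin, \emph{Local behavior of solutions of quasi-linear equations}, Acta Math. \textbf{111} (1964), 247--302.

\bibitem{Tal1} G.~Talenti, \emph{Elliptic equations and rearrangements}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4) \textbf{3} (1976), 697--718.

\bibitem{Tal2} G.~Talenti, \emph{Nonlinear elliptic equations, rearrangements of functions and Orlicz spaces}, Ann. Mat. Pura Appl. (4) \textbf{120} (1979), 159--184.

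\bibitem{Tol} P.~Tolksdorf, \emph{Regularity for a more general class of quasilinear elliptic equations}, J. Differential Equations \textbf{51} (1984), 126--150.

\bibitem{WX} J.~Wei and X.~Xu, \emph{Classification of solutions of higher order conformally invariant equations}, Math. Ann. \textbf{313} (1999), 207--228.

\end{thebibliography}

\end{document}
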